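\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\OS}{O_{\mc S}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{hypothesis}[lemma]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title{Existence and classification of minimal mass blow-up for the cubic
Schr\"odinger equation on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the focusing cubic Schr\"odinger equation on an arbitrary closed
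surface, and on the hyperbolic plane, at the mass of the Euclidean ground
state. By treating the metric as a perturbation of the flat one at the scale
of a concentrated soliton, we construct solutions that blow up at any given
point with any given contraction speed, velocity, and phase. This settles a
problem raised by Banica, Carles, and Duyckaerts. We then show that there are
no other finite-time blow-up solutions of this mass in the energy space, which
extends Merle's theorem to curved surfaces. As a consequence, we obtain the
sharp energy threshold for global existence at the critical mass in terms of
the Gauss curvature.
\end{abstract}

\section{Introduction}

\noindent The focusing cubic Schr\"odinger equation
\begin{equation}\label{eq:NLS}
i\partial_tu+\Delta u+|u|^2u=0
\end{equation}
on a Riemannian surface $(M,g)$ conserves the $L^2$-norm and the energy
\[ E(u)=\frac12\int_M|\nabla u|^2-\frac14\int_M|u|^4 . \]
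In the plane the equation is $L^2$-critical, and the onset of blow-up is
governed by the \emph{ground state} $Q$, the positive radial decaying solution
of $\Delta Q-Q+Q^3=0$. Solutions in $H^1(\R^2)$ with
$\|u\|_{L^2}<\|Q\|_{L^2}$ are global \cite{Wei83}, whereas
\[ \frac1{|t|}\,Q\Big(\frac x{|t|}\Big)e^{\frac i{|t|}-\frac{i|x|^2}{4|t|}},
\qquad t<0, \]
has the mass of $Q$ and blows up at $t=0$. A theorem of Merle \cite{Mer93}
says that, up to symmetries, this is the only $H^1$ solution of minimal mass
that blows up in finite time.

The mass threshold does not change on a curved surface (Lemma \ref{lem:GN}).
However, the example above comes from the pseudoconformal symmetry and Merle's
proof from the associated virial identity, and curvature destroys both. Burq,
G\'erard, and Tzvetkov \cite{BGT03} constructed minimal mass blow-up solutions
on plane domains and flat tori. Banica, Carles, and Duyckaerts \cite{BCD11}
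treated noncompact rotationally symmetric surfaces whose curvature vanishes at
the pole. They point out in \cite[Section 1.3]{BCD11} that the hyperbolic
plane is beyond their method and that the case of non-flat compact surfaces is
open, even under strong symmetry assumptions.

\subsection{Main results}
We solve both the existence and the classification problem, with no assumption
on symmetry or curvature.

\begin{hypothesis}\label{hyp}
$(M,g)$ is a smooth closed Riemannian surface or the hyperbolic plane.
\end{hypothesis}

We write $K$ for the Gauss curvature and $d$ for the distance. Under
Hypothesis \ref{hyp}, Eq.~\eqref{eq:NLS} is locally well-posed in $H^1(M)$,
and a solution ceases to exist at a finite time only if
$\|\nabla u(t)\|_{L^2}\to\infty$, see \cite{BGT04,AP09}. For
$\theta_0\in\R/2\pi\mathbb Z$, $\mu_0>0$, $x_0\in M$, and $\xi_0\in T_{x_0}M$
we set
\[ S(t):=\frac{e^{i\theta_0+i/(\mu_0^2|t|)}}{\mu_0|t|}\,
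Q\left(\frac{d(\,\cdot\,,\exp_{x_0}(t\xi_0))}{\mu_0|t|}\right),\qquad t<0. \]
We also need the positive constant
$c_Q:=\frac16\int_{\R^2}Q^2+\frac1{24}\int_{\R^2}|y|^2Q^4$.

\begin{theorem}[Existence and uniqueness]\label{thm:ex}
Assume Hypothesis \ref{hyp}. For every $(\theta_0,\mu_0,x_0,\xi_0)$ there is
exactly one $H^1$ solution $u$ of Eq.~\eqref{eq:NLS}, defined for small $t<0$,
such that $\|u(t)-S(t)\|_{L^2}\to0$ as $t\to0-$. It satisfies
$\|u\|_{L^2}=\|Q\|_{L^2}$,
\begin{equation}\label{eq:rate}
\|u(t)-S(t)\|_{L^2}+|t|\,\|\nabla(u(t)-S(t))\|_{L^2}\lesssim|t|,
\end{equation}
and
\begin{equation}\label{eq:energy}
E(u)=\tfrac18\mu_0^2\|yQ\|_{L^2}^2+\tfrac18|\xi_0|^2\|Q\|_{L^2}^2-c_QK(x_0).
\end{equation}
Different parameters give different solutions.
\end{theorem}

\begin{theorem}[Classification]\label{thm:class}
Assume Hypothesis \ref{hyp}. Let $u$ be an $H^1$ solution of
Eq.~\eqref{eq:NLS} with $\|u\|_{L^2}=\|Q\|_{L^2}$ whose forward time of
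existence $T$ is finite. Then $u(T+\,\cdot\,)$ is one of the solutions from
Theorem \ref{thm:ex}.
\end{theorem}

Thus every minimal mass blow-up has the rate $(T-t)^{-1}$, and the solutions
that blow up at a given time form a six-parameter family, as in the plane. The
geometry shows up in the energy.

\begin{corollary}[Sharp energy threshold]\label{cor:energy}
A minimal mass solution of energy $E$ that blows up in finite time at the
point $x_0$ exists if and only if $E>-c_QK(x_0)$. In particular, every $H^1$
solution with $\|u\|_{L^2}=\|Q\|_{L^2}$ and $E(u)\le-c_Q\max K$ is global, and
the bound cannot be raised.
\end{corollary}

\begin{remark}
The starting point is the work of Borthwick, Donninger, Lenzmann, and Marzuola
\cite{BDLM19} on standing waves of large frequency on warped products. They
conjugate by the square root of the volume density and rescale, so that at
length scale $\lambda$ the geometry becomes an $O(\lambda^2)$ perturbation of
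the equation for $Q$. For the cubic equation on a surface they find that the
$\lambda^2$ term in the mass of the soliton cancels. We apply this procedure
to a soliton that moves and contracts. The cancellation is what makes the
construction work: without it, the scale would be subject to a force
$\ddot\lambda\sim K/\lambda$.
\end{remark}

\begin{remark}
The main obstacle to Theorem \ref{thm:class} is that radiation cannot leave a
closed surface. It could conceivably keep a fixed amount of energy while its
mass tends to zero, by returning to the soliton again and again and moving to
ever higher frequencies. Virial identities do not detect this. We rule it out
in Proposition \ref{prop:norad} by averaging the equation in time.
\end{remark}

\subsection{Further related results}
The closest earlier classification is due to Rapha\"el and Szeftel
\cite{RS11}. They consider the nonlinearity $k(x)|u|^2u$ on $\R^2$ and prove
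existence and uniqueness at a nondegenerate maximum of $k$. We borrow from
them the use of a refined profile and of a mixed energy--Morawetz functional,
see also \cite{LMR16}. Boulenger \cite{Bou12} obtained blow-up on noncompact
rotationally symmetric manifolds that may be curved at the pole. Constructions
that integrate backward from the singular time go back to \cite{Mer90,BW97}.
The commutator estimate in Proposition \ref{prop:norad} is modeled on the one
of Constantin, E, and Titi \cite{CET94} for the Euler equations.

For properties of minimal mass blow-up on plane domains we refer to
\cite{Ban04}, for blow-up criteria on hyperbolic space to \cite{BD15}, and for
the classification in $L^2(\R^2)$ to \cite{Dod23}. Our results concern finite
time only. Concentration in infinite time is studied in \cite{MR18} on the
plane and in \cite{Che26} on the torus.

\section{Preliminary transformations}

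\subsection{Notation and the Euclidean operator}
We write $\|\cdot\|$ for the $L^2$-norm, $\la u,w\ra=\Re\int u\bar w$, and
$\|w\|_{\sigma,\lambda}=\|(1-\lambda^2\Delta)^{\sigma/2}w\|$. We set
$f(u)=|u|^2u$, so that $f'(u)w=|u|^2w+2\Re(\bar uw)u$. The symbol
$\OS(\delta)$ denotes a function on the plane all of whose Schwartz seminorms
are $O(\delta)$, and $O(\lambda^\infty)$ means $O(\lambda^j)$ for every $j$.
The inequalities
\[ \|w\|_{L^3}^3\lesssim\|w\|^2\|w\|_{H^1},\qquad
\|w\|_{L^4}^2\lesssim\|w\|\|w\|_{H^1},\qquad
\|w\|_{L^6}^3\lesssim\|w\|\|w\|_{H^1}^2 \]
are used without comment.

Let $L=-\Delta+1-f'(Q)$ and $\Lambda=1+y\cdot\nabla$ on $\R^2$. We recall the
following facts from \cite{Wei85,Kwo89}, see also \cite[Section 1.5]{MR18}.
The kernel of $L$ is spanned over $\R$ by $iQ,\partial_1Q,\partial_2Q$, and
every Schwartz function orthogonal to it has a Schwartz preimage. We have
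\begin{equation}\label{eq:alg}
L\Lambda Q=-2Q,\quad L(iy_jQ)=-2i\partial_jQ,\quad L(i|y|^2Q)=-4i\Lambda Q,
\quad L\rho=\tfrac14|y|^2Q,
\end{equation}
where the last equation defines a real radial function $\rho$. With
\[ \mc Z:=\{i\rho,\ |y|^2Q,\ i\Lambda Q,\ y_1Q,\ y_2Q,\
i\partial_1Q,\ i\partial_2Q\}, \]
there are $c,C>0$ such that
\begin{equation}\label{eq:coerflat}
\la L\varepsilon,\varepsilon\ra\ge c\|\varepsilon\|_{H^1}^2
-C\la\varepsilon,Q\ra^2-C\sum_{Z\in\mc Z}\la\varepsilon,Z\ra^2 .
\end{equation}
Finally, with $\kappa:=\frac14\|yQ\|^2$, integration by parts and
\eqref{eq:alg} give
\begin{equation}\label{eq:prod}
\la\Lambda Q,Q\ra=\la\Lambda Q,|y|^2Q^3\ra=0,\qquad
\la\Lambda Q,|y|^2Q\ra=-4\kappa,\qquad\la\rho,Q\ra=\tfrac\kappa2 .
\end{equation}

\subsection{Conjugation in moving normal coordinates}
Fix $r_0>0$ below the injectivity radius and a radial cutoff $\chi$ that is
supported in $|z|<r_0$ and equals $1$ near $0$. In normal coordinates
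$z\in T_xM$, the density $\Theta=\sqrt{\det g}$ satisfies
$\Theta^{1/2}\Delta\Theta^{-1/2}=\partial_ig^{ij}\partial_j-V$, where
\begin{gather*}
\Theta=1-\tfrac16K(x)|z|^2+O(|z|^3),\qquad V=-\tfrac13K(x)+O(|z|),\\
g^{ij}=\delta^{ij}+\tfrac13K(x)(|z|^2\delta^{ij}-z^iz^j)+O(|z|^3).
\end{gather*}
Along a curve $x(t)$ we identify tangent spaces by parallel transport. Then
$\partial_t\exp_{x(t)}z$ has the coordinate expression
$\dot x+\mc X(z)\dot x$ with $\mc X(z)=O(|z|^2)$, because it is the endpoint
of a Jacobi field with initial value $\dot x$ and initial derivative $0$. If
$u(t,\exp_{x(t)}z)=\Theta^{-1/2}\Psi(t,z)$, then $\partial_tu$ corresponds to
$\partial_t\Psi-D_{\dot x+\mc X\dot x}\Psi$, where
$D_X:=X\cdot\nabla+\frac12\dv X$. Here the term of order zero is dictated by
the fact that $\Psi\mapsto u$ preserves the $L^2$-norm.

We use parameters $p=(\gamma,\lambda,b,x,\beta)$ with $\gamma,b\in\R$,
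$\lambda>0$, $x\in M$, $\beta\in T_xM$, and we assume that
$q:=(\lambda,b,\beta)$ is small. With $\Gamma=\beta\cdot y-\frac b4|y|^2$,
define
\[ (\mc T\Phi)(\exp_x\lambda y):=\lambda^{-1}\Theta(\lambda y)^{-1/2}
e^{i\gamma+i\Gamma(y)}\Phi(y). \]
This is an $L^2$-isometry on functions supported in $|\lambda y|<r_0$. Other
Schwartz functions are tacitly multiplied by $\chi(\lambda y)$ first, which
changes them by $\OS(\lambda^\infty)$.

Let $p(t)$ be a $C^1$ curve and $ds=\lambda^{-2}dt$. Given a scalar $F$ and a
vector $G$, to be chosen below, we define $m=(m_0,\dots,m_4)$ by
\begin{gather*}
m_0=\gamma_s-1-|\beta|^2,\qquad m_1=\frac{\lambda_s}\lambda+b,\qquad
m_2=\frac{x_s}\lambda-2\beta,\\
m_3=b_s+b^2-F,\qquad m_4=\beta_s+b\beta-G.
\end{gather*}
The chain rule shows that $u=\mc T\Phi$ satisfies
\begin{equation}\label{eq:conj}
i\partial_tu+\Delta u+f(u)=\lambda^{-2}\mc T\big[i\Phi_s+\mc U(\Phi)+\mc M\Phi\big],
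\end{equation}
where
\begin{align*}
\mc U(\Phi)&=\Delta\Phi-\Phi+\Theta(\lambda y)^{-1}f(\Phi)+\mc B\Phi
+\big(\tfrac14F|y|^2-G\cdot y\big)\Phi,\\
\mc B&=e^{-i\Gamma}\Big(\partial_i\big(g^{ij}(\lambda y)-\delta^{ij}\big)\partial_j
-\lambda^2V(\lambda y)-2iD_{\mc X(\lambda y)\beta}\Big)e^{i\Gamma},\\
\mc M&=\mc M_0+m_1\,y\cdot\nabla\Gamma+m_2\cdot\nabla\Gamma
-ie^{-i\Gamma}D_{\mc X(\lambda y)m_2}e^{i\Gamma},\\
\mc M_0&=-m_0-im_1\Lambda-im_2\cdot\nabla+\tfrac14m_3|y|^2-m_4\cdot y .
\end{align*}
The operator $\mc B$ is formally self-adjoint. The coefficients of $\mc B$ and
of $\mc M-\mc M_0$ are $O(\lambda^2)$ and $O(|q||m|)$, respectively, up to
powers of $|y|$.

\subsection{Coercivity on the surface}
For $1\le A\le\infty$ we set
$\psi_A=(1+d(x,\cdot)^2/(A\lambda)^2)^{-3/2}$.

\begin{lemma}\label{lem:coer}
Let $W=\mc T(Q+\OS(\lambda^2))$. If $A$ is large and $q$ is small, then
\begin{multline*}
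\int\psi_A|\nabla w|^2+\frac{\|w\|^2}{\lambda^2}-\la f'(W)w,w\ra\\
\ge c\left(\int\psi_A|\nabla w|^2+\frac{\|w\|^2}{\lambda^2}\right)
-\frac C{\lambda^2}\Big(\la w,W\ra^2+\sum_{Z\in\mc Z}\la w,\mc TZ\ra^2\Big)
\end{multline*}
for all $w\in H^1(M)$, with $c,C>0$ independent of $A$ and $p$.
\end{lemma}

\begin{proof}
Take $\chi_1^2+\chi_2^2=1$ with $\chi_1=1$ on $B(x,R\lambda)$ and $\chi_1=0$
outside $B(x,2R\lambda)$. Splitting $w$ into $\chi_1w$ and $\chi_2w$ costs
$O(R^{-2})\lambda^{-2}\|w\|^2$. On the support of $\chi_2$ we have
$\lambda|W|\to0$ as $R\to\infty$, so the potential term is negligible there.
For fixed $R$, on the support of $\chi_1$, the rescaled metric, $\psi_A$, and
$e^{i\Gamma}$ converge to $\delta_{ij}$, $1$, and $1$ as $A\to\infty$ and
$q\to0$. Hence \eqref{eq:coerflat} applies to $\mc T^{-1}(\chi_1w)$. Removing
$\chi_1$ from the scalar products changes them by $o(1)\|w\|$ as
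$R\to\infty$. It remains to choose first $R$, then $A$ and $q$.
\end{proof}

\section{Existence of blow-up solutions}

\subsection{The approximate soliton}
When $m=0$, the derivative $\partial_s$ acts on functions of $(y,q,x)$ as
\[ \mc A:=-b\lambda\partial_\lambda+2\lambda\beta\cdot\nabla_x
+(F-b^2)\partial_b+(G-b\beta)\cdot\partial_\beta, \]
where $\nabla_x$ is the covariant derivative.

\begin{proposition}\label{prop:profile}
There are $F(q,x)\in\R$ and $G(q,x)\in T_xM$, smooth up to $\lambda=0$, and a
profile $P(\,\cdot\,;q,x)$ on $T_xM$, supported in $|\lambda y|<r_0$, with the
following properties.
\begin{itemize}
\item We have $\|P\|=\|Q\|$, and $P-Q$, $\lambda\partial_\lambda P$,
$\nabla_xP$, $\partial_bP$, $\partial_\beta P$ are $\OS(\lambda^2)$.
\item We have $F=O(\lambda^2|q|^2)$ and $G=O(\lambda^2|q|)$.
\item We have $i\mc AP+\mc U(P)=\OS(|q|^\infty)$.
\end{itemize}
\end{proposition}

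\begin{proof}
We first work with formal power series in $q$ such that $P-Q$, $F$, and $G$
are divisible by $\lambda^2$. Then $\mc A$ raises the degree by at least one,
and both $\Psi:=i\mc AP+\mc U(P)$ and $a:=\|P\|^2-\|Q\|^2$ are divisible by
$\lambda^2$. We start from $P=Q$, $F=G=0$.

Suppose that $\Psi$ and $a$ contain no terms of degree less than $k\ge2$, and
let $\Psi_k,a_k$ be their parts of degree $k$. By the self-adjointness of
$\mc B$,
\[ \Im\int\Psi\bar P=\tfrac12\mc Aa . \]
The right-hand side has degree at least $k+1$, so $\la\Psi_k,iQ\ra=0$. Adding
terms $P_k,F_k,G_k$ of degree $k$ removes $\Psi_k$ and $a_k$ if
\[ LP_k=\Psi_k+\big(\tfrac14F_k|y|^2-G_k\cdot y\big)Q,\qquad
2\la P_k,Q\ra=-a_k . \]
Since $\la y_iQ,\partial_jQ\ra=-\frac12\delta_{ij}\|Q\|^2$, there is a unique
$G_k$ that makes the right-hand side of the first equation orthogonal to
$\ker L$. By $L\Lambda Q=-2Q$ and \eqref{eq:prod}, the second equation is then
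equivalent to
\[ \kappa F_k=\la\Psi_k,\Lambda Q\ra-a_k . \]
We fix $P_k$ by $P_k\perp\ker L$. The new terms are divisible by $\lambda^2$,
smooth in $x$, and independent of any choice of frame.

For $k=2$ we have $a_2=0$ and
\[ \Psi_2=\lambda^2K(x)\big(\tfrac13Q+\tfrac16|y|^2Q^3\big). \]
Thus $G_2=0$ because $\Psi_2$ is radial, and $F_2=0$ by \eqref{eq:prod}. This
is the cancellation from \cite[Section 6.1]{BDLM19}. Furthermore, the
construction is invariant under
$(\lambda,\beta,y,G)\mapsto(-\lambda,-\beta,-y,-G)$ and under
$(b,\beta,P)\mapsto(-b,-\beta,\bar P)$. So $F$ is even in $(\lambda,\beta)$
and even in $(b,\beta)$. This excludes the monomials $\lambda^3$,
$\lambda^2b$, and $\lambda^2\beta_j$, whence $F_3=0$.

We now apply Borel's lemma to $\lambda^{-2}(P-Q)$, $\lambda^{-2}F$, and
$\lambda^{-2}G$, with cutoffs depending only on $|q|$. Then we multiply $P$ by
$\chi(\lambda y)$ and by the factor $1+O(\lambda^2|q|^\infty)$ that normalizes
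its mass. The Taylor remainders of the coefficients of $\mc U$ grow
polynomially in $y$, so they are absorbed by the Schwartz seminorms.
\end{proof}

From now on we use the notation
\begin{gather*}
W=W(p):=\mc TP,\qquad\Omega:=-\Delta W+\lambda^{-2}W-f(W),\qquad
L_W:=-\Delta+\lambda^{-2}-f'(W),\\
\mc R:=i\partial_tW+\Delta W+f(W),\qquad N(w):=f(W+w)-f(W)-f'(W)w .
\end{gather*}

\begin{lemma}\label{lem:W}
We have
\begin{align}
\lambda^2E(W)&=\tfrac\kappa2b^2+\tfrac12\|Q\|^2|\beta|^2-c_QK(x)\lambda^2
+O(\lambda^2|q|),\label{eq:EW}\\
\Omega&=\lambda^{-2}\mc T\big[ib\Lambda Q-2i\beta\cdot\nabla Q+\OS(|q|^2)\big],
\label{eq:Om}\\
\mc R&=\lambda^{-2}\mc T\big[\mc M_0Q+\OS(|q||m|+|q|^\infty)\big].\label{eq:R}
\end{align}
Moreover, if $i\partial_tw+\Delta w+f'(W)w=\mc F$ and $Z$ is a fixed Schwartz
function, then
\begin{equation}\label{eq:pair}
\lambda^2\frac d{dt}\la w,\mc TZ\ra=\la w,\mc TL(iZ)\ra
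+\lambda^2\la\mc F,i\mc TZ\ra+O\big((\lambda^2+|m|)\|w\|\big).
\end{equation}
\end{lemma}

\begin{proof}
The Euclidean energy of $P$ is
$-\la Q,P-Q\ra+O(\lambda^4)=O(\lambda^4)$, because $\|P\|=\|Q\|$. The phase
$\Gamma$ contributes $\frac12\int|\nabla\Gamma|^2Q^2$, and $V$ and
$\Theta^{-1}$ contribute $-c_QK\lambda^2$. The $\lambda^2$ term of $g^{ij}$
does not act on radial functions. This gives \eqref{eq:EW}. Eq.~\eqref{eq:Om}
follows by expanding $\Delta(e^{i\Gamma}Q)$. Eq.~\eqref{eq:R} follows from
\eqref{eq:conj} and $P_s-\mc AP=\OS(\lambda^2|m|)$.

Finally, by \eqref{eq:conj}, the function $\varepsilon=\mc T^{-1}w$ solves
$i\varepsilon_s=L\varepsilon+\lambda^2\mc T^{-1}\mc F$ on $|\lambda y|<r_0$,
up to a linear operator with coefficients $O(\lambda^2+|m|)$. Testing with
$iZ$ yields \eqref{eq:pair}.
\end{proof}

It is often convenient to multiply $u$, $W$, $\mc R$, and $\mc T$ by $e^{-is}$
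without changing notation. We call this the \emph{rotating frame}. It does not
affect any scalar product, and in it $i\partial_tW=\Omega+\mc R$. In
particular, if $|q|\lesssim\lambda$ and $|m|\lesssim\lambda^2$, then in the
rotating frame
\begin{equation}\label{eq:Wt}
\partial_tW=\lambda^{-2}\mc T\big[b\Lambda Q-2\beta\cdot\nabla Q+\OS(\lambda^2)\big],
\qquad\|\partial_tW\|_{L^\infty}\lesssim\lambda^{-2}.
\end{equation}

\subsection{The reduced flow}
In terms of $\mu:=b/\lambda$ and $v:=\beta/\lambda$, the definition of $m$
reads
\begin{equation}\label{eq:ode}
\begin{gathered}
\dot\lambda=-\mu+\frac{m_1}\lambda,\qquad\dot x=2v+\frac{m_2}\lambda,\qquad
\dot\gamma=\frac{1+m_0}{\lambda^2}+|v|^2,\\
\dot\mu=\frac{F+m_3-bm_1}{\lambda^3},\qquad
\nabla_tv=\frac{G+m_4-\beta m_1}{\lambda^3}.
\end{gathered}
\end{equation}
By Proposition \ref{prop:profile}, $\lambda^{-3}F$ and $\lambda^{-3}G$ are
smooth functions of $(\lambda,\mu,x,v)$ up to $\lambda=0$, and
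$\lambda^{-3}F=O(\lambda)$. Hence the system with $m=0$ has a unique solution
with $(\lambda,\mu,x,v)=(0,\mu_0,x_0,\frac12\xi_0)$ at $t=0$. For $t<0$ it
satisfies $\lambda=\mu_0|t|+O(|t|^3)$ and
$d(x(t),\exp_{x_0}(t\xi_0))=O(t^2)$. We may therefore normalize the phase by
\[ \gamma=\theta_0+\frac1{\mu_0^2|t|}+O(|t|). \]
We denote this trajectory by $p^*(t)$. Then
\begin{equation}\label{eq:WS}
\|W(p^*(t))-S(t)\|_{1,\lambda}\lesssim|t|.
\end{equation}
For the rest of this section $p=p^*$, so that $\lambda\simeq|t|$ and
$\|\mc R\|_{H^1}=O(|t|^\infty)$.

\subsection{Analysis of the linearized flow}

\begin{proposition}\label{prop:lin}
There is a $k>0$ such that, for small $t<t_1<0$, every $H^1$ solution of
$i\partial_tw+\Delta w+f'(W)w=\mc F$ satisfies
\[ \|w(t)\|_{H^1}\lesssim|t_1|^{-k}\|w(t_1)\|_{H^1}
+\int_t^{t_1}|t'|^{-k}\|\mc F(t')\|_{H^1}\,dt' . \]
\end{proposition}

\begin{proof}
By density we may assume that $w$ is smooth. We use the rotating frame and
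write $w=\vartheta\,iW+\zeta$, where $\vartheta\in\R$ is determined by
$\la\zeta,\mc T(i\rho)\ra=0$. This is possible by \eqref{eq:prod}. Since
$L_W(iW)=i\Omega$,
\[ i\partial_t\zeta=L_W\zeta+\dot\vartheta W+\mc F_1,\qquad
\mc F_1:=\mc F-i\vartheta\mc R . \]
Let $a=\la\zeta,W\ra$ and $\sigma_Z=\la\zeta,\mc TZ\ra$. Put
$\mc Z_1=\{i\Lambda Q,i\partial_jQ\}$ and $\mc Z_2=\{|y|^2Q,y_jQ\}$, and
define $\nu\ge0$ by
\[ \nu^2=\lambda^2\la L_W\zeta,\zeta\ra+\lambda^2\vartheta^2
+C_1\Big(\frac{a^2}{\lambda^4}+\sum_{Z\in\mc Z_1}\frac{\sigma_Z^2}{\lambda^2}
+\sum_{Z\in\mc Z_2}\sigma_Z^2\Big). \]
For large $C_1$, Lemma \ref{lem:coer} with $A=\infty$ shows that $\nu^2$
controls $\|\zeta\|_{1,\lambda}^2$ and each of the terms in its definition.
In particular,
$\lambda^2\|w\|_{H^1}\lesssim\nu\lesssim\lambda^{-2}\|w\|_{H^1}$.

We apply \eqref{eq:pair} to $\zeta$. The choice $Z=i\rho$ gives
$|\dot\vartheta|\lesssim\lambda^{-2}\nu+\|\mc F_1\|$. For
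$Z\in\mc Z_1\cup\mc Z_2$ we have $\la W,i\mc TZ\ra=O(\lambda^2)$. Moreover,
$\la\zeta,\mc TQ\ra=a+O(\lambda^2\nu)=O(\lambda^2\nu)$. So \eqref{eq:alg}
yields
\[ |\dot\sigma_Z|\lesssim\nu+\|\mc F_1\|\quad(Z\in\mc Z_1),\qquad
|\dot\sigma_Z|\lesssim\lambda^{-1}\nu+\|\mc F_1\|\quad(Z\in\mc Z_2). \]
Next, $\dot a=\la\mc F_1,iW\ra-\la\zeta,i\mc R\ra$ and
\[ \frac d{dt}\la L_W\zeta,\zeta\ra=\la(\partial_tL_W)\zeta,\zeta\ra
-2\dot\vartheta\la\zeta,i\Omega\ra-2\la L_W\zeta,i\mc F_1\ra . \]
Here $\partial_tL_W$ has norm $O(\lambda^{-3})$ on $L^2$ by \eqref{eq:Wt}, and
$\|\Omega\|\lesssim\lambda^{-1}$ by \eqref{eq:Om}. Altogether,
\[ \Big|\frac d{dt}\nu^2\Big|\lesssim|t|^{-1}\nu^2+|t|^{-2}\nu\|\mc F\|_{H^1}, \]
and Gronwall's inequality finishes the proof.
\end{proof}

\subsection{Existence of the solution}

\begin{proposition}\label{prop:ex}
There is exactly one $H^1$ solution $u$ of Eq.~\eqref{eq:NLS} for small $t<0$
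with $\|u(t)-W(p^*(t))\|_{H^1}=O(|t|^\infty)$.
\end{proposition}

\begin{proof}
The function $w=u-W$ has to solve
\begin{equation}\label{eq:w}
i\partial_tw+\Delta w+f'(W)w=-N(w)-\mc R .
\end{equation}
For $j\ge k+5$ and small $t_0<0$, let $B_j\subset C([t_0,0),H^1)$ be the unit
ball for the norm
\[ \|w\|_{B_j}=\sup_{t_0\le t<0}|t|^{-j}
\big(\|w(t)\|_{H^1}+\|w\|_{L^4([t,0),L^\infty)}\big). \]
For $w\in B_j$, let $\mc Kw$ be the Duhamel integral from $t=0$ of the
right-hand side of \eqref{eq:w}, taken with respect to the linearized flow.
For $w_1,w_2\in B_j$ and $\delta=w_1-w_2$ we have
\[ \|N(w_1)-N(w_2)\|_{H^1}\lesssim|t|^{-2}\Big(1+\sum_l\|w_l\|_{L^\infty}\Big)
\sum_l\big(\|w_l\|_{L^\infty}\|\delta\|_{H^1}
+\|w_l\|_{H^1}\|\delta\|_{L^\infty}\big). \]
Summing over dyadic time intervals, we obtain from Proposition \ref{prop:lin}
that the integral converges and that
$\|\mc Kw_1-\mc Kw_2\|_{H^1}\lesssim|t|^{2j-k-2}\|\delta\|_{B_j}$. We bound
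the $L^4L^\infty$-norm on $[t,t/2]$ by Lemma \ref{lem:Str} with $\lambda=1$.
This loses a factor $|t|^{-2}$, since $f'(W)$ has norm $O(|t|^{-3})$ on $H^1$.
Thus $\mc K$ has Lipschitz constant $O(|t_0|)$ on $B_j$. Likewise,
$\|\mc K0\|_{B_j}=O(|t_0|^\infty)$. So $\mc K$ has a unique fixed point in
$B_j$. The balls are nested, hence the fixed points for different $j$ agree
near $t=0$, and $\|w\|_{H^1}=O(|t|^\infty)$.

Conversely, let $w$ solve \eqref{eq:w} with $\|w\|_{H^1}=O(|t|^\infty)$. By
Lemma \ref{lem:Str} and \eqref{eq:tri}, it belongs to $B_j$ for small $t_0$.
Letting $t_1\to0$ in Proposition \ref{prop:lin}, applied to $w-\mc Kw$, we see
that it is the fixed point.
\end{proof}

\section{Classification of blow-up solutions}

\noindent In this section $u$ is as in Theorem \ref{thm:class} and $t$ is
close to $T$. Implicit constants may depend on $E(u)$.

\subsection{Modulation}
For a given $W$ we define
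\[ \Pi(w)=\tfrac14|W+w|^4-\tfrac14|W|^4-\Re(f(W)\bar w),\qquad
\mc H(w)=\frac12\|\nabla w\|^2+\frac{\|w\|^2}{2\lambda^2}-\int\Pi(w), \]
as well as
\[ \mc E=\|\nabla w\|^2+\lambda^{-2}\|w\|^2,\qquad
n(Z)=\lambda^2\la N(w),\mc TZ\ra . \]

\begin{lemma}\label{lem:mod}
There is a $C^1$ curve $p(t)$, with $\lambda(t)\to0$ as $t\to T$, such that
$w:=u-W(p)$ satisfies $\la w,\mc TZ\ra=0$ for all $Z\in\mc Z$. Furthermore,
\begin{gather}
|\mu|+|v|+\mc E\lesssim1,\qquad\mc H(w)\simeq\mc E,\label{eq:apriori}\\
|m|\lesssim\lambda\|w\|+O(\lambda^\infty)\lesssim\lambda^2,\label{eq:m}\\
\kappa\dot\mu=\lambda^{-3}\big(n(\Lambda Q)-\|w\|^2\big)
+O\big(\lambda+\lambda^{-1}\|w\|\big).\label{eq:mu}
\end{gather}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:cc} there are parameters with $\lambda\to0$, $b=\beta=0$,
and $\|u-W\|_{1,\lambda}\to0$. By \eqref{eq:prod}, the matrix of scalar
products between $\mc Z$ and the directions
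$iQ,\Lambda Q,i|y|^2Q,\partial_jQ,iy_jQ$ is invertible. The implicit function
theorem thus gives locally unique parameters that satisfy the orthogonality
conditions, with $|q|+\|w\|_{1,\lambda}\to0$. They are $C^1$ in time because
$u\in C^1H^{-1}$.

From $\|u\|=\|W\|$ we get $\la w,W\ra=-\frac12\|w\|^2$ and
\begin{equation}\label{eq:split}
E(u)=E(W)+\la\Omega,w\ra+\mc H(w).
\end{equation}
Lemma \ref{lem:coer} gives $\mc H(w)\simeq\mc E$. By \eqref{eq:Om} and
orthogonality, $\lambda^2\la\Omega,w\ra=O(|q|^2\|w\|)$. Now \eqref{eq:EW}
implies $b^2+|\beta|^2+\lambda^2\mc E\lesssim\lambda^2$, which is
\eqref{eq:apriori}.

In particular, $\|w\|\lesssim\lambda$ and $\|w\|_{H^1}\lesssim1$, so
$|n(Z)|\lesssim\|w\|^2$. We apply \eqref{eq:pair} to Eq.~\eqref{eq:w} with
$Z\in\mc Z$. Using \eqref{eq:R}, we find
\[ \la\mc M_0Q,iZ\ra=\la w,\mc TL(iZ)\ra-n(iZ)
+O(\lambda|m|+\lambda^2\|w\|+\lambda^\infty). \]
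By \eqref{eq:alg}, the first term on the right vanishes unless $Z=i\Lambda Q$.
In that case it equals $2\la w,\mc TQ\ra=-\|w\|^2+O(\lambda^2\|w\|)$. The
left-hand sides form an invertible linear system for $m$, and \eqref{eq:m}
follows. For $Z=i\Lambda Q$ the left-hand side is $\kappa m_3$. Inserting this
in \eqref{eq:ode} and using $F=O(\lambda^4)$ gives \eqref{eq:mu}.
\end{proof}

By \eqref{eq:ode} and \eqref{eq:m},
\begin{equation}\label{eq:speeds}
\dot\lambda=-\mu+O(\lambda),\qquad|\dot x|\lesssim1,\qquad
|\dot\mu|+|\nabla_tv|\lesssim\lambda^{-1}.
\end{equation}
From here on we work in the rotating frame, where
\begin{equation}\label{eq:wrot}
i\partial_tw=\mc H'(w)-\mc R,\qquad\mc H'(w)=L_Ww-N(w).
\end{equation}

\subsection{Virial estimates}
For a real vector field $X$ on $M$, let $J_X=\Im\int\bar w\,X\cdot\nabla w$.
In normal coordinates $z=\lambda y$ at $x(t)$, we define
\[ X=\chi(z)\,\frac y{(1+|y|^2/A^2)^{1/2}},\qquad Y=\chi(z)\,v . \]
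We also introduce
\begin{gather*}
\mc D=\int\psi_A|\nabla w|^2+\frac{\|w\|^2}{\lambda^2},\qquad
\mc V=\frac12\dot J_X+\frac{\|w\|^2-n(\Lambda Q)}{\lambda^3},\\
\mc I=\mc H(w)+\frac\mu2J_X-J_Y .
\end{gather*}

\begin{lemma}\label{lem:virial}
If $A$ is large and fixed, then $\mc I\simeq\mc E$ and, for some $c>0$,
\begin{gather}
c\,\frac{\mc D}\lambda-O(\mc E+\lambda^\infty)\le\mc V
\le O\Big(\frac{\mc E}\lambda+\lambda^\infty\Big),\label{eq:V}\\
\dot{\mc I}=\mu\mc V+O(\mc E+\lambda^\infty).\label{eq:I}
\end{gather}
\end{lemma}

\begin{proof}
In this proof, ``Err'' denotes any term of size $O(\mc E+\lambda^\infty)$,
with constants that may depend on $A$. Since
$|J_X|+|J_Y|\lesssim\lambda\mc E$, we have $\mc I\simeq\mc E$.

For either of the two fields, $\dot J_X=J_{\partial_tX}+2\la D_Xw,i\partial_tw\ra$.
We insert \eqref{eq:wrot} and integrate by parts, using
\[ X\cdot\nabla\Pi(w)=\Re\big((f(W+w)-f(W))\,\overline{X\cdot\nabla w}\big)
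+\Re\big(N(w)\,\overline{X\cdot\nabla W}\big). \]
The result is
\begin{align*}
\tfrac12\dot J_X={}&\Re\int\nabla X(\nabla w,\nabla\bar w)
-\frac14\int|w|^2\Delta\dv X+\la N(w),X\cdot\nabla W\ra\\
&+\tfrac12J_{\partial_tX}+\la w,D_X\mc R\ra
+O\left(\int|\dv X|\big(|W||w|^3+|w|^4\big)\right).
\end{align*}
Since $i\partial_tw+\Delta w\in CL^2$, this identity is justified by spectral
truncation. By \eqref{eq:speeds}, both fields are bounded and their first
derivatives in space and time are $O(\lambda^{-1})$. Together with
\eqref{eq:R} and \eqref{eq:m}, this shows that the second line is Err.

The spatial derivatives of $Y$ are bounded, and
$Y\cdot\nabla W=\lambda^{-1}\mc T[v\cdot\nabla Q+\OS(\lambda)]$. Hence
\begin{equation}\label{eq:JY}
\dot J_Y=2\lambda^{-3}n(v\cdot\nabla Q)+\text{Err}.
\end{equation}
For $X$ we have
\begin{gather*}
\lambda\nabla X\ge(\psi_A-C_A\lambda)g,\qquad
\lambda^3|\Delta\dv X|\le CA^{-2}+C_A\lambda,\\
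X\cdot\nabla W=\lambda^{-1}\mc T\big[y\cdot\nabla Q+\OS(A^{-2}+\lambda)\big].
\end{gather*}
Moreover, $n(Q)=\lambda^2\la f'(W)w,w\ra+O(\lambda\|w\|^2)$ and
$\Lambda Q=Q+y\cdot\nabla Q$. Therefore,
\[ \lambda\mc V\ge\mc D-\la f'(W)w,w\ra-CA^{-2}\lambda^{-2}\|w\|^2
-\lambda\,\text{Err}, \]
with $C$ independent of $A$. Lemma \ref{lem:coer} now gives the lower bound in
\eqref{eq:V}. The upper bound is immediate from the formula for $\dot J_X$.

Next, \eqref{eq:wrot} yields
\[ \frac d{dt}\mc H(w)=-\frac{\dot\lambda}{\lambda^3}\|w\|^2
-\la N(w),\partial_tW\ra+\la L_Ww-N(w),i\mc R\ra . \]
This is legitimate in $H^1$ because, by \eqref{eq:split}, only the conserved
energy and pairings of $w$ with smooth functions are differentiated. By
\eqref{eq:alg}, $L(i\mc M_0Q)$ is a linear combination of $Q$, $i\Lambda Q$,
and $i\partial_jQ$. Thus, by orthogonality and
$\la w,\mc TQ\ra=O(\lambda\|w\|)$, the last term is
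$O(\lambda^{-3}|m|\|w\|+\lambda^\infty)=\text{Err}$. With \eqref{eq:Wt} we
arrive at
\[ \frac d{dt}\mc H(w)=\lambda^{-3}\Big(\mu\big(\|w\|^2-n(\Lambda Q)\big)
+2n(v\cdot\nabla Q)\Big)+\text{Err}. \]
Combining this with \eqref{eq:JY} and $\dot\mu J_X=\text{Err}$ proves
\eqref{eq:I}.
\end{proof}

\begin{corollary}\label{cor:int}
We have $\int^T(\mc D/\lambda+|\mc V|)\,dt<\infty$. The function $\mu$ has a
limit $\mu_0\ge0$ at $T$, and
\begin{equation}\label{eq:mulow}
\mu(t)\ge-C\lambda(t)-C\int_t^T\mc E .
\end{equation}
\end{corollary}

\begin{proof}
Let $\tilde\mu=\mu-J_X/(2\kappa)=\mu+O(\lambda)$. By \eqref{eq:mu},
$\kappa\dot{\tilde\mu}=-\mc V+O(\lambda+\mc D^{1/2})$. As $\tilde\mu$ is
bounded and $\mc V$ is bounded from below, $\mc V$ is integrable and
$\tilde\mu$ converges. By \eqref{eq:V}, $\mc D/\lambda$ is integrable as well.
The limit $\mu_0$ is nonnegative because $\dot\lambda\to-\mu_0$ and
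$0<\lambda\to0$.

Young's inequality and \eqref{eq:V} also give
$\dot{\tilde\mu}\le C_2(\lambda+\mc E)$. Put
$\eta=\tilde\mu+2C_2(T-t)\lambda$. Since
$\dot\lambda=-\tilde\mu+O(\lambda)$, we find for $t$ near $T$ that
\[ \dot\eta\le C_2\mc E-2C_2(T-t)\eta . \]
Integration from $T$, where $\eta\to\mu_0\ge0$, yields \eqref{eq:mulow}.
\end{proof}

\subsection{Absence of radiation}
Corollary \ref{cor:int} controls the gradient of $w$ only near the soliton.
The next result excludes energy anywhere else.

\begin{proposition}\label{prop:norad}
We have $\mc E(t)\to0$ as $t\to T$.
\end{proposition}

\begin{proof}
Put $\mc D_1=\mc D+\lambda^2$, so that $\mc D_1/\lambda$ is integrable. We
write \eqref{eq:wrot} as $i\partial_tw+\Delta w=\mc F$. By \eqref{eq:apriori},
\eqref{eq:m}, and \eqref{eq:tri},
\begin{equation}\label{eq:Fb}
\|\mc F\|\lesssim\lambda^{-1}\mc D_1^{1/2},\qquad
\|\mc F\|_{7/8,\lambda}\lesssim\lambda^{-1},\qquad
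\|\mc R\|+\lambda^2\|\Delta\mc R\|\lesssim\mc D_1^{1/2}.
\end{equation}
On a time interval $I$ of length $O(\lambda^2)$, the values of $\lambda$ and
the weights $\psi_A$ at different times are comparable, by \eqref{eq:speeds}.
If $|I|\simeq\lambda^2$, Lemma \ref{lem:Str} gives
$\|w\|_{L^4(I,L^\infty)}\lesssim\lambda^{1/2}$ and thus
$\int_I\|w\|_{L^\infty}\lesssim|I|$. Consequently,
\begin{equation}\label{eq:Linf}
\int^T\|w\|_{L^\infty}\,dt<\infty .
\end{equation}

\emph{Step 1: Choice of the averaging time.}
Fix $t_0$. For small $\ell>0$, let $\tau=\ell^2$ and
\[ [h](t)=\frac1\tau\int_{t-\tau}^th(t')\,dt',\qquad w^\tau=[w]. \]
Let $t_\ell>t_0$ be the first time at which $\lambda=\ell$. Since
$|\dot\lambda|\lesssim1$, we have $\ell/2\le\lambda\le2\ell$ on an interval
$[t_\ell,t_\ell+c\ell]$. By Corollary \ref{cor:int}, the mean of $\mc D$ over
this interval tends to $0$ as $\ell\to0$. So it contains a time $t_1$ with
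$[\mc D](t_1)\to0$. On $[t_0,t_1]$ we have $\tau\le4\lambda^2$.

\emph{Step 2: Increments.}
Let $t\in[t_0,t_1]$ and $t'\in[t-\tau,t]$. Put $\delta=w(t)-w(t')$ and
$\omega=\psi_A^{1/2}$, with the weight taken at time $t$. We test the equation
with $\delta$ and with $\omega^2\delta$ and integrate over $[t',t]$. By
\eqref{eq:Fb} and $|\nabla\omega|\lesssim\omega/\lambda$, this gives
\[ \|\delta\|^2\lesssim\tau,\qquad
\|\omega\delta\|^2\lesssim\tau\big(\mc D_1(t)+\mc D_1(t')+[\mc D_1](t)\big). \]
Both $\delta$ and $\omega\delta$ are bounded in $H^1$. Hence
\begin{equation}\label{eq:inc}
\|\delta\|_{L^3}^3\lesssim\tau,\qquad
\|\omega\delta\|_{L^3}^3\lesssim\tau\big(\mc D_1(t)+\mc D_1(t')+[\mc D_1](t)\big).
\end{equation}

\emph{Step 3: The energy of the average.}
We write $\mc H_t$ for the functional $\mc H$ at time $t$. Averaging
\eqref{eq:wrot}, we obtain
\[ i\partial_tw^\tau=\mc H_t'(w^\tau)+\mc C_1+\mc C_2-[\mc R], \]
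where, with the average taken over $t'$,
\[ \mc C_1=\big[\mc H_{t'}'(w(t'))-\mc H_t'(w(t'))\big],\qquad
\mc C_2=f(W(t)+w^\tau)-\big[f(W(t)+w(t'))\big]. \]
As $w^\tau\in C^1H^1$, it follows that
\[ \frac d{dt}\mc H_t(w^\tau)=(\partial_t\mc H_t)(w^\tau)
-\la\mc C_1+\mc C_2-[\mc R],\partial_tw^\tau\ra . \]
Let $\mc D_*=\mc D_1(t)+\mc D_1(t-\tau)+[\mc D_1](t)$. We estimate the four
terms in turn.

By \eqref{eq:Wt}, the first one is
$O(\lambda^{-3}\|w^\tau\|^2)=O(\mc D_*/\lambda)$.

Again by \eqref{eq:Wt}, $\|\mc C_1\|\lesssim\tau\lambda^{-3}[\|w\|]$. Since
$\tau\partial_tw^\tau=w(t)-w(t-\tau)$, the contribution of $\mc C_1$ is
$O(\mc D_*/\lambda)$.

For $[\mc R]$ we use $\partial_tw^\tau=i[\Delta w-\mc F]$ and move the
Laplacian onto $\mc R$. By \eqref{eq:Fb}, this term is also
$O(\mc D_*/\lambda)$.

In $\mc C_2$, the linear term of the Taylor expansion of $f$ at $W(t)+w^\tau$
has average zero. Therefore,
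\[ |\mc C_2|\lesssim\Big[\big(|W(t)|+|w^\tau|+|w(t')|\big)\,|w(t')-w^\tau|^2\Big]. \]
We have $|w(t')-w^\tau|\le|\delta|+[|\delta|]$ and
$|W(t)|\lesssim\lambda^{-1}\omega^3$, and $\tau\partial_tw^\tau$ is itself an
increment. H\"older's inequality and \eqref{eq:inc} thus give
\[ |\la\mc C_2,\partial_tw^\tau\ra|\lesssim\mc D_*/\lambda+[\|w\|_{L^\infty}]. \]

Integrating in time, we conclude that
\begin{equation}\label{eq:avg}
\mc H_{t_0}(w^\tau(t_0))\le\mc H_{t_1}(w^\tau(t_1))
+C\int_{t_0-\tau}^T\Big(\frac{\mc D_1}\lambda+\|w\|_{L^\infty}\Big)dt,
\end{equation}
with $C$ independent of $t_0$ and $\ell$.

\emph{Step 4: The limit $\ell\to0$.}
At $t_1$ we have $\tau\simeq\lambda^2$, so
$\|\partial_tw^\tau\|+\|[\mc F]\|\lesssim\lambda^{-1}$. Hence
\[ \|\nabla w^\tau\|^2=\la i\partial_tw^\tau-[\mc F],w^\tau\ra
\lesssim\lambda^{-1}\|w^\tau\|\lesssim[\mc D](t_1)^{1/2}\to0, \]
and $\mc H_{t_1}(w^\tau(t_1))\to0$. At the fixed time $t_0$ we have
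$w^\tau\to w$ in $H^1$. So \eqref{eq:avg} and \eqref{eq:apriori} imply
\[ \mc E(t_0)\lesssim\int_{t_0}^T\Big(\frac{\mc D_1}\lambda+\|w\|_{L^\infty}\Big)dt. \]
By Corollary \ref{cor:int} and \eqref{eq:Linf}, the right-hand side tends to
$0$ as $t_0\to T$.
\end{proof}

\subsection{Conclusion}

\begin{proposition}\label{prop:class}
There are parameters $(\theta_0,\mu_0,x_0,\xi_0)$ with $\mu_0>0$ such that, in
the original frame, $\|u(T+t)-W(p^*(t))\|_{H^1}=O(|t|^\infty)$ as $t\to0-$.
\end{proposition}

\begin{proof}
Fix $j\ge1$. By Proposition \ref{prop:norad}, $\mc I\to0$, so \eqref{eq:I}
gives
\[ \mc I(t)\le\int_t^T\big(-\mu\mc V+C\mc E+C\lambda^j\big). \]
Where $\mu\ge0$, we have $-\mu\mc V\lesssim\mc E+\lambda^j$ by \eqref{eq:V}.
Where $\mu<0$, we use \eqref{eq:mulow} together with
$\lambda|\mc V|\lesssim\mc E+\lambda^j$ and the integrability of $|\mc V|$.
In total, $\mc E(t)\lesssim\int_t^T(\mc E+\lambda^j)$, and Gronwall's
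inequality yields
\[ \mc E(t)\lesssim\int_t^T\lambda^j . \]
Let $\lambda_*(t)=\sup_{[t,T)}\lambda$. By \eqref{eq:mulow} and
\eqref{eq:speeds}, we now have $\dot\lambda\le C\lambda_*$. Hence
$\lambda_*(t)\le\lambda(t)+C(T-t)\lambda_*(t)$, so $\lambda_*\le2\lambda$ near
$T$. It follows that $\mc E=O(\lambda^\infty)$, and then
$m=O(\lambda^\infty)$ by \eqref{eq:m}.

The system \eqref{eq:ode} now gives
$|\dot\lambda|+|\dot\mu|\lesssim\lambda+|\mu|$. If $\mu_0$ were $0$,
Gronwall's inequality from $T$ would force $\lambda\equiv0$. So $\mu_0>0$ and
$\lambda\simeq T-t$. The derivatives of $x$ and $v$ are bounded, so $(x,v)$
converges to some $(x_0,\frac12\xi_0)$. Thus $(\lambda,\mu,x,v)$ solves the
smooth reduced system up to an error $O((T-t)^\infty)$, and it differs from
the exact solution with the same limit by $O((T-t)^\infty)$. The same holds
for $\dot\gamma$, and hence for $\gamma$ once $\theta_0$ is chosen suitably.
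This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:ex} and \ref{thm:class} and of
Corollary \ref{cor:energy}]
The solution from Proposition \ref{prop:ex} satisfies \eqref{eq:rate} by
\eqref{eq:WS}. Its mass and energy are the limits of those of $W(p^*(t))$, so
$\|u\|=\|Q\|$, and \eqref{eq:EW} gives \eqref{eq:energy}. By Propositions
\ref{prop:class} and \ref{prop:ex}, every solution as in Theorem
\ref{thm:class} is a time translate of one of these.

If two model functions satisfy $\|S_1(t)-S_2(t)\|\to0$, then they concentrate
at the same point $x_0$. Rescaling by $|t|$ around $x_0$ shows that they have
the same $\mu_0$ and $\xi_0$, and then also the same $\theta_0$. So different
parameters give different solutions. Finally, any $H^1$ solution with
$\|u(t)-S(t)\|\to0$ has the mass of $Q$ and concentrates, so it blows up at
$t=0$. It therefore belongs to our family, and its parameters are those of
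$S$. This proves both theorems.

The corollary follows from \eqref{eq:energy}, since $\mu_0>0$ is arbitrary,
and from the symmetry $u(t)\mapsto\bar u(-t)$.
\end{proof}

\appendix

\section{Background material}

\noindent We collect three standard tools in the scale-dependent form used
above. Note that the surfaces $(M,\lambda^{-2}g)$ with $0<\lambda\le1$ have
uniformly bounded geometry.

\subsection{A Strichartz estimate}
For $\phi\in C_c^\infty(\R)$, $0<h\le1$, and any interval $J$ of length at
most $h$, we have
\begin{equation}\label{eq:BGT}
\|e^{it\Delta}\phi(h^2\Delta)w\|_{L^4(J,L^4)}\lesssim\|w\| .
\end{equation}
On closed surfaces this is the semiclassical estimate of \cite{BGT04}. On the
hyperbolic plane it follows from the global estimate of \cite{AP09}. The
embedding $H^1\cdot H^1\cdot H^1\subset H^{7/8}$ on $(M,\lambda^{-2}g)$ reads
\begin{equation}\label{eq:tri}
\|w_1w_2w_3\|_{7/8,\lambda}\lesssim\lambda^{-2}
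\|w_1\|_{1,\lambda}\|w_2\|_{1,\lambda}\|w_3\|_{1,\lambda}.
\end{equation}

\begin{lemma}\label{lem:Str}
Let $0<\lambda\le1$ and $|I|\lesssim\lambda^2$. If $w\in C(I,H^1)$ solves
$i\partial_tw+\Delta w=\mc F$, then
\[ \|w\|_{L^4(I,L^\infty)}\lesssim\lambda^{-1/2}
\Big(\sup_I\|w\|_{1,\lambda}+\int_I\|\mc F\|_{7/8,\lambda}\Big). \]
\end{lemma}

\begin{proof}
Denote the bracket by $B$. The part of $w$ with frequencies below
$\lambda^{-1}$ is $O(\lambda^{-1}\|w\|)$ in $L^\infty$, which suffices. Let
$w_h$ be the part with frequency $h^{-1}$, for dyadic $h\le\lambda$. We cover
$I$ by $O(\lambda/h)$ intervals of length $h$. On each of them we use
\eqref{eq:BGT}, Duhamel's formula, and the elliptic estimate
$\|w_h\|_{L^\infty}\lesssim h^{-1/2}(\|w_h\|_{L^4}+h^2\|\Delta w_h\|_{L^4})$.
This gives
\[ \|w_h\|_{L^4(I,L^\infty)}\lesssim(\lambda/h)^{1/4}h^{-1/2}(h/\lambda)^{7/8}B
=\lambda^{-1/2}(h/\lambda)^{1/8}B, \]
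which is summable in $h$.
\end{proof}

\subsection{Concentration at the minimal mass}
On the plane we have $\|u\|_{L^4}^4\le2\|Q\|^{-2}\|u\|^2\|\nabla u\|^2$, with
equality only for multiples of translates and dilates of $Q$
\cite{Wei83,Kwo89}.

\begin{lemma}\label{lem:GN}
For every $\epsilon>0$ there is a $C_\epsilon$ such that, for all
$u\in H^1(M)$,
\[ \|u\|_{L^4}^4\le\big(2\|Q\|^{-2}+\epsilon\big)\|u\|^2
\big(\|\nabla u\|^2+C_\epsilon\|u\|^2\big). \]
In particular, solutions with $\|u\|<\|Q\|$ are global.
\end{lemma}

\begin{proof}
Take a uniformly locally finite partition $\sum\chi_j^2=1$ subordinate to
small normal charts. Then $\|u\|_{L^4}^2\le\sum\|\chi_ju\|_{L^4}^2$. Apply the
Euclidean inequality to each term, followed by the Cauchy--Schwarz inequality
and $\sum\|\nabla(\chi_ju)\|^2\le\|\nabla u\|^2+C\|u\|^2$.
\end{proof}

\begin{lemma}\label{lem:cc}
Suppose that $\|u_n\|=\|Q\|$, that $E(u_n)$ is bounded, and that
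$\|\nabla u_n\|\to\infty$. Then there are parameters $p_n$ with
$\lambda_n\to0$ and $b_n=\beta_n=0$ such that
$\|u_n-W(p_n)\|_{1,\lambda_n}\to0$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence. Let
$\lambda_n=\|\nabla Q\|/\|\nabla u_n\|$ and consider $U_n=\lambda_nu_n$ on
$(M,\lambda_n^{-2}g)$. These functions are bounded in $H^1$ and their energies
tend to $0$, so their $L^4$-norms stay away from $0$. Covering by unit balls,
we find centers around which $U_n$ converges weakly, in normal coordinates, to
some nonzero $U\in H^1(\R^2)$. Let $r_n$ be the difference between $U_n$ and a
truncation of $U$ at a radius that tends slowly to infinity.

By weak convergence and the Brezis--Lieb lemma,
$\|r_n\|^2\to\|Q\|^2-\|U\|^2$ and $E(U)+E(r_n)\to0$. We have $E(U)\ge0$, and
Lemma \ref{lem:GN} gives $E(r_n)\ge c\|\nabla r_n\|^2-o(1)$. So $E(U)=0$ and
$\|\nabla r_n\|\to0$. By the equality case above, $\|U\|=\|Q\|$ and $U$ equals
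$Q$ up to phase, translation, and $L^2$-scaling. Hence $r_n\to0$ in $H^1$,
which is the claim after adjusting the parameters.
\end{proof}

\end{document}
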